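# Convergence of the Immersed Boundary Method for an Elastic Membrane in 3-D Stokes Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Peskin's fully discrete immersed boundary method for a closed elastic membrane of zero thickness in a periodic 3-D Stokes flow. The grid, the marker mesh and the width of the delta function are refined together. We prove that the method converges on every time interval on which the exact membrane is smooth, embedded and taut. The mean error of the markers and the drift of the enclosed volume are of first order, uniformly in time. No filter is used, and nothing is assumed about the computed surface. The proof splits the error into a stretching part, controlled by the energy identity, and a displacement part, controlled by the leading term of the contour equation. A truncation argument deals with markers that accumulate in one grid cell.

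## 1. Introduction

### 1.1. Presentation of the Problem

The immersed boundary (IB) method [Pe1, Pe2] computes the motion of an elastic structure in a viscous fluid. The fluid lives on a fixed grid, the structure is carried by moving markers, and the two communicate through a regularized delta function. This paper asks whether the method converges for a thin membrane in three dimensions, the setting in which it is used for capsules and cells [EP].

Let $S\subset\mathbb R^3$ be a smooth closed connected reference surface. The membrane $Y(\cdot,t):S\to\mathbb R^3$ has the energy
$$E(Y)=\int_S W(s,\nabla Y)\,ds,$$
where $\nabla$ is the tangential gradient. We assume that $W(s,G)$ is smooth on $S\times\mathbb R^{3\times3}$, with
$$|\partial_G^2W|\le C,\qquad |\partial_s\partial_GW|\le C(1+|G|).$$
We write $\Sigma=\partial_GW$ and usually omit the argument $s$. The elastic force $F$ is defined by $\int_SF\cdot\xi=-\int_S\Sigma(\nabla Y):\nabla\xi$ for all $\xi$. In $\Omega=\mathbb R^3/\mathbb Z^3$ the motion is governed by
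$$-\Delta v+\nabla p=\int_SF\,\delta(x-Y)\,ds,\qquad \operatorname{div}v=0,\qquad \int_\Omega v=0,\qquad \partial_tY=v(Y,t).\tag{1.1}$$
This is the 3-D Peskin problem. The Hookean case is $W=\frac12|G|^2$.

We now describe the scheme. Let $1/h\in\mathbb N$ and $\kappa\in\{1,2\}$. The pressure lives on $\Omega_h^0=h\mathbb Z^3/\mathbb Z^3$, and the $i$-th velocity component lives on $\Omega_h^i=\Omega^0_h+\frac{\kappa h}2\mathbf e_i$. The gradient $\nabla^h$ has the components
$$\partial_i^hg(x)=\frac{g(x+\frac{\kappa h}{2}\mathbf e_i)-g(x-\frac{\kappa h}2\mathbf e_i)}{\kappa h},$$
and $\Delta_h$ is the seven-point Laplacian. Thus $\kappa=1$ is the staggered grid and $\kappa=2$ is the collocated grid of [Pe2].

The markers are the vertices $s_k\in S$ of a polyhedral surface, which the nearest-point projection maps bijectively onto $S$. Its triangles $\tau$ have diameters and inradii in $[h/c_S,c_Sh]$, where $c_S$ is any fixed constant. We identify piecewise linear functions with their lifts to $S$, and denote the hat functions by $N_k$. For $X=\sum_kX_kN_k$ we set
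$$E_h(X)=\sum_\tau|\tau|\,W(s_\tau,\nabla_\tau X),$$
where $s_\tau$ is a vertex of $\tau$ and $\nabla_\tau$ is the gradient on the flat triangle.

Let $\delta_h(x)=h^{-3}\prod_i\omega(x_i/h)$, extended periodically. Here $\omega$ is Lipschitz, has compact support, and satisfies
$$\sum_{j\in\mathbb Z}\omega(j-r)=1,\qquad\sum_{j\in\mathbb Z}(j-r)\,\omega(j-r)=0\qquad(r\in\mathbb R).\tag{1.2}$$
Peskin's four-point function is an example. A grid field $\varphi$ is interpolated by $(J\varphi)_i(x)=h^3\sum_{y\in\Omega_h^i}\varphi_i(y)\delta_h(y-x)$. With $t_n=n\Delta t$ and $X_k^0=Y(s_k,0)$, the IB method is
$$\begin{cases}-\Delta_hu^n+\nabla^hp^n=-\displaystyle\sum_k\frac{\partial E_h}{\partial X_k}(X^n)\,\delta_h(\cdot-X_k^n),\\[2mm] \nabla^h\cdot u^n=0,\qquad u^n\text{ has zero mean},\\[1mm] X_k^{n+1}=X_k^n+\Delta t\,Ju^n(X_k^n).\end{cases}\tag{1.3}$$

### 1.2. Related Results

In two dimensions, Lin–Tong [LT] and Mori–Rodenberg–Spirn [MRS] prove well-posedness of the Stokes immersed boundary problem. Li [Li] treats strings with both bending and stretching energy, and Tong–Wei [TW] treat the Navier–Stokes case. In three dimensions, García-Juárez–Kuo–Mori–Strain [GKMS] construct local solutions, and García-Juárez–Haziot–Kuo–Mori–Zhou [GHKMZ] prove global stability at critical regularity.

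Less is known about the numerical method. Mori [Mo] proves convergence of the 2-D velocity field for a prescribed curve and force, and applies this to a small-amplitude dynamic problem. Liu–Mori [LM] and Saito–Sugitani [SS] give further estimates for stationary problems.

For moving strings, Tong [To] studies a 2-D model with a regularized delta function and no grid. He proves convergence either under assumed uniform bounds on the regularized strings or after inserting a Fourier filter. The obstacle he identifies is that regularization removes the damping of high frequencies.

Milewski–Peskin [MP] prove convergence of a fully discrete scheme for one particle, with a delta function of fixed width. They note that convergence for the fully coupled singular equations is unproved. To our knowledge, no convergence theorem is available for a moving membrane in three dimensions.

### 1.3. Main Results

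We write $\|\cdot\|_p$ for the norm of $L^p(S)$ and $d$ for the geodesic distance on $S$. With forward differences $\partial_j^+$, we put
$$a_h(u,\varphi)=h^3\sum_{i,j}\sum_{y\in\Omega_h^i}\partial_j^+u_i(y)\,\partial_j^+\varphi_i(y),\qquad|\varphi|_h=a_h(\varphi,\varphi)^{1/2}.$$
The error is $e^n=\sum_ke^n_kN_k$, where $e_k^n=X_k^n-Y(s_k,t_n)$.

We make two assumptions on the exact solution, with constants $\beta_1,\beta_2>0$. The first excludes self-intersection:
$$\operatorname{dist}_\Omega\big(Y(s,t),Y(s',t)\big)\ge\beta_1d(s,s').\tag{1.4}$$
The second says that the membrane is taut. For $G_0=\nabla Y(s,t)$ and every $G$ that annihilates the normal to $S$ at $s$,
$$W(G)-W(G_0)-\Sigma(G_0):(G-G_0)\ge\beta_2|G-G_0|^2.\tag{1.5}$$
This is automatic for uniformly convex $W$. Nonconvex examples are given in Section 6.

The plan of the proof has a loose parallel in [Li]. There the shape and the stretching of a string are separate unknowns, estimated in different coordinates and at different regularities. The estimates combine the energy identity with the leading dissipative part of the contour equation.

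We measure the numerical error at two regularities. The stretching error $\|\nabla e\|_2^2$ is a material quantity, and the energy identity bounds it without any damping of high frequencies. The displacement $\|e\|_{6/5}$ controls the volume of fluid between the two surfaces. Its estimate uses the contour equation only at scales above $h^{1/2}$.

**Theorem 1.1** (Convergence of the membrane). *Let $Y\in C^\infty(S\times[0,T])$ solve (1.1) and satisfy (1.4)–(1.5). There are $h_0,c_0,C>0$, depending only on $Y,T,W,\omega$ and $c_S$, with the following property. If $h\le h_0$ and $0<\Delta t\le c_0h^2$, then for all $t_n\le T$,*
$$\|e^n\|_{6/5}\le Ch,\qquad\|\nabla e^n\|_2\le Ch^{1/2},\qquad\max_k|e_k^n|\le Ch^{1/2}|\log h|.$$

**Theorem 1.2** (Convergence of the velocity and the volume). *Under the same hypotheses,*
$$\sum_{t_{n+1}\le T}\Delta t\,|u^n-v(t_n)|_h^2\le Ch,\qquad\max_{t_n\le T}\big|\operatorname{Vol}(X^n)-\operatorname{Vol}(Y(0))\big|\le Ch.$$
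*Here $v$ is restricted to the grid and $\operatorname{Vol}$ is the signed enclosed volume.*

**Remark 1.1.** The time $T$ and the deformation may be arbitrarily large. Smoothness of the exact solution is a hypothesis, as is usual in error analysis. The second estimate of Theorem 1.2 bounds the leakage studied in [PP].

**Remark 1.2.** The three-dimensional problem is critical for the energy method. The bound $\|\nabla e\|_2^2\le Ch$ allows a patch of diameter $h^{1/2}$ to collapse into one grid cell. Estimating such patches directly gives a superlinear inequality for the error divided by $h$, and hence convergence for a short time only. Section 5 removes this restriction.

We also use the relative energy method, Aubin–Nitsche duality, and the maximal function selection of good points from [AF]. Our modified velocity in Section 3.2 has a precedent in the compensating fields of Fischer–Hensel [FH].

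Section 2 puts the scheme in variational form. Section 3 contains the estimates at a fixed time. Section 4 bounds the two parts of the error, and Section 5 proves the theorems. Section 6 discusses other cases. The appendices contain the proofs of the auxiliary lemmas.

## 2. Reformulation of the Problem

In this section we write both problems in variational form and record their energy laws.

### 2.1. The grid and the continuum

Let $V$ be the space of divergence-free fields in $H^1(\Omega)$ with zero mean, and let $a(z,\xi)=\int_\Omega\nabla z:\nabla\xi$. Let $V_h$ be the space of grid fields with zero mean and $\nabla^h\cdot\varphi=0$. Put $J_X\varphi=\sum_kJ\varphi(X_k)N_k$. The total force in (1.3) vanishes, so (1.3) is equivalent to $u^n\in V_h$ and
$$a_h(u^n,\varphi)=-dE_h(X^n)[J_{X^n}\varphi]\quad(\varphi\in V_h),\qquad X^{n+1}=X^n+\Delta t\,J_{X^n}u^n.\tag{2.1}$$

The gradients and area elements of the polyhedral surface and of $S$ agree up to factors $1+O(h)$; see [DE]. Hence, for piecewise linear $X$ and $\xi$,
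$$\begin{aligned}|E_h(X)-E(X)|&\le Ch(1+\|\nabla X\|_2^2),\\ \Big|dE_h(X)[\xi]-\int_S\Sigma(\nabla X):\nabla\xi\Big|&\le Ch(1+\|\nabla X\|_2)\|\nabla\xi\|_2.\end{aligned}\tag{2.2}$$

For $z\in V$, let $\operatorname{osc}(z)=\sup_{|y|\le h}\|\nabla z(\cdot+y)-\nabla z\|_{L^2(\Omega)}$. The next lemma is proved in Appendix B.

**Lemma 2.1.** *There are linear maps $\Pi:V\to V_h$ and $R:V_h\to V$ with the following properties. Each nodal value of $\Pi z$ is an average of $z$ against a symmetric probability density of radius $Ch$. Each value $R\varphi(x)$ is, componentwise, a convex combination of nodal values within distance $Ch$ of $x$. For $1\le r\le\infty$,*
$$\|\partial_j^+\Pi z\|_{L^r(\mathrm{grid})}\le C\|\nabla z\|_{L^r},\qquad\|\nabla R\varphi\|_{L^2}\le|\varphi|_h.\tag{2.3}$$
*Moreover,*
$$\begin{aligned}|a_h(\Pi z,\varphi)-a(z,R\varphi)|&\le C\operatorname{osc}(z)|\varphi|_h,\\|a_h(\Pi z,\Pi z')-a(z,z')|&\le C\operatorname{osc}(z)\operatorname{osc}(z').\end{aligned}\tag{2.4}$$

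### 2.2. Velocity of the membrane

Fix $t$. The surface $\Gamma=Y(S,t)$ separates $\Omega$ into two domains $\Omega^\pm$. For a density $f:S\to\mathbb R^3$, define $z_f\in V$ and $K_tf$ by
$$a(z_f,\xi)=\int_Sf\cdot\xi(Y)\quad(\xi\in V),\qquad K_tf=z_f\circ Y.$$
Then $v=z_F$, and the contour equation is $\partial_tY=K_tF$. With $M=\partial_G^2W(\nabla Y)$, we define $L_t$ by
$$\int_SL_tf\cdot\xi=\int_SM\nabla K_tf:\nabla\xi.\tag{2.5}$$
Thus $-L_t$ is the adjoint of the leading part of the linearized contour equation.

We fix $\gamma=1/100$. The next two lemmas are proved in Appendix A. Their constants are uniform in $t\in[0,T]$.

**Lemma 2.2.** *Let $f$ be smooth. Then $z_f=\operatorname{curl}\Psi_f$ with $\Psi_f\in C^{1,1}(\Omega)$, and $\Psi_f|_{\Omega^+}$ has an extension $\Psi_f^e$ to $\Omega$. For $\alpha\in\{\gamma,3/5\}$,*
$$\|\Psi_f\|_{C^{2,\alpha}(\overline{\Omega^\pm})}+\|\Psi_f^e\|_{C^{2,\alpha}(\Omega)}\le C\|f\|_{C^\alpha},\qquad\operatorname{osc}(z_f)\le Ch^{1/2}\|f\|_2.$$

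**Lemma 2.3.** *Let $2\le q<\infty$, $0<\theta\le T+1$ and $0<\alpha<1$. The operator $-L_t$ generates a smoothing analytic semigroup on $L^q(S)$, and*
$$\|e^{-\theta L_t}f\|_{W^{j,q}}\le C\theta^{-j}\|f\|_q\quad(j=0,1,2),\qquad\|e^{-\theta L_t}f\|_{C^\alpha}\le C\theta^{-\alpha-2/q}\|f\|_q.$$
*Also $\|K_tf\|_{H^1}\le C\|f\|_2$ and $\|(L_t-L_{t'})f\|_q\le C|t-t'|\,\|f\|_{W^{1,q}}$.*

### 2.3. Energy Dissipation

**Lemma 2.4.** *We have $\frac d{dt}E(Y)=-a(v,v)$ and*
$$E_h(X^{n+1})-E_h(X^n)\le-\Delta t\,|u^n|_h^2+C\Delta t^2\|\nabla J_{X^n}u^n\|_2^2.$$

*Proof.* First, $\frac d{dt}E(Y)=-\int_SF\cdot v(Y)=-a(v,v)$. For the second statement, use Taylor's formula, the bound on $\partial_G^2W$, and (2.1) with $\varphi=u^n$. ∎

## 3. A Priori Estimates

In this section we fix a time $t$ and an arbitrary marker configuration $X$. We write $Y_k=Y(s_k,t)$ and $e_k=X_k-Y_k$, and we set
$$A=\|\nabla e\|_2^2,\qquad P=\|e\|_{6/5},\qquad Q=h+A+P,\qquad r_k=h+|e_k|.$$
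We assume that $h$ is small and $Q\le h^{3/4}$. In particular $\|\nabla X\|_2\le C$. We freely use the equivalence $\|\xi\|_p^p\simeq h^2\sum_k|\xi_k|^p$ for piecewise linear $\xi$.

### 3.1. Preliminaries

Choose $c_1\ge1$ so that the disc $B(s_k,c_1h)\subset S$ contains all triangles meeting $s_k$. Let $g_k$ be the supremum, over $r\ge c_1h$, of the mean of $|\nabla e|$ on $B(s_k,r)$.

Apply the inverse inequality on the smallest disc and the Poincaré inequality on successive dyadic discs. For $r\ge c_1h$ this gives
$$\big|e_k-\operatorname{mean}_{B(s_k,r)}e\big|\le C\min\big\{|\log h|\,\|\nabla e\|_{L^2(B(s_k,r))},\ rg_k\big\}.\tag{3.1}$$
Consequently
$$\max_k|e_k|\le C(P+|\log h|A^{1/2}),\qquad|e_j-e_k|\le Cd(s_j,s_k)(g_j+g_k).\tag{3.2}$$
In particular $r_k|\log h|^2\le1$.

Call $k$ *good* if $g_k\le\varepsilon_*$, and *bad* otherwise, where $\varepsilon_*$ is a small fixed constant. By (1.4) and (3.2), good markers satisfy $\operatorname{dist}_\Omega(X_j,X_k)\ge\frac12\beta_1d(s_j,s_k)$. The Hardy–Littlewood maximal theorem gives $h^2\sum_kg_k^2\le CA$, so
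$$h^2\,\#\{k\text{ bad}\}\le CA.\tag{3.3}$$

**Lemma 3.1.** *For $\varphi\in V_h$, let $b_k=\sup_{s\in\operatorname{supp}N_k}|J\varphi(X_k)-R\varphi(Y(s))|$. Then*
$$\|J\varphi\|_{L^\infty}\le Ch^{-1/2}|\varphi|_h,\qquad\|\nabla J_X\varphi\|_2^2\le CQh^{-3}|\varphi|_h^2,\tag{3.4}$$
$$h^2\sum_kb_k\le CQh^{-1/2}|\varphi|_h,\qquad h^2\sum_{|e_k|\le2h^{1/2}}b_k\le CQ^{1/2}|\varphi|_h.\tag{3.5}$$

*Proof.* Let $\hat\varphi$ be the periodic trilinear interpolant of $\varphi$, and put
$$m_r(x)=r^{-1/2}\|\nabla\hat\varphi\|_{L^2(B(x,r))}.$$
Then $m_r\le Cr^{-1/2}|\varphi|_h$ for bounded $r$.

Both $J\varphi(x)$ and $R\varphi(x)$ combine nearby nodal values with bounded weights of sum one. So they differ from the mean of $\hat\varphi$ on $B(x,h)$ by at most $Cm_{Ch}(x)$. Similarly $|\nabla J\varphi|\le Ch^{-1}m_{Ch}$. By the Poincaré inequality, the means on two neighbouring balls of radius comparable to $r$ differ by at most $Cm_{Cr}$.

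Below, $r$ runs over the numbers $2^jh$, $j\ge0$. Passing from scale $h$ to scale $1$ proves the first bound in (3.4). Passing from $X_k$ up to scale $r_k$, and then down to $Y_k$, gives
$$b_k\le C\sum_{r\le r_k}\big(m_{Cr}(X_k)+m_{Cr}(Y_k)\big).\tag{3.6}$$

Suppose that at most $\nu$ points of a family $\{x_k\}$ lie in any ball of radius $Cr$. Then Fubini's theorem gives
$$h^2\sum_km_{Cr}(x_k)^2\le C\nu h^2r^{-1}|\varphi|_h^2.\tag{3.7}$$
For the points $Y_k$, and for the good points $X_k$, we have $\nu\le C(r/h)^2$. Chebyshev's inequality gives $h^2\#\{k:r_k\ge r\}\le C\min\{1,(Q/r)^{6/5}\}$. By Cauchy–Schwarz, these points contribute to $h^2\sum b_k$ at most
$$C|\varphi|_h\sum_rr^{1/2}\min\{1,(Q/r)^{3/5}\}\le CQ^{1/2}|\varphi|_h.$$

By (3.3), the bad points $X_k$ contribute at most $CA\sum_rr^{-1/2}|\varphi|_h\le CAh^{-1/2}|\varphi|_h$. Since $Q\ge h$, the first bound in (3.5) follows.

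Now keep only the bad points with $|e_k|\le2h^{1/2}$. Only scales $r\le3h^{1/2}$ occur in (3.6). If such points lie in a ball of radius $Cr$, the corresponding $Y_k$ lie in a ball of radius $Ch^{1/2}$. Hence $\nu h^2\le Ch$. By (3.3) and (3.7), their contribution is at most
$$C|\varphi|_h\sum_rA^{1/2}(h/r)^{1/2}\le CA^{1/2}|\varphi|_h.$$
This proves the second bound in (3.5).

It remains to estimate $\nabla J_X\varphi$. A triangle with three good vertices has an image of diameter at most $Ch$. On it, $|\nabla J_X\varphi|\le Ch^{-1}m_{Ch}(X_k)$ for any vertex $k$. By (3.7), such triangles contribute at most $Ch^{-1}|\varphi|_h^2$ to $\|\nabla J_X\varphi\|_2^2$.

On the other triangles, $|\nabla J_X\varphi|\le Ch^{-3/2}|\varphi|_h|\nabla X|$. By (3.3), the integral of $|\nabla X|^2$ over them is at most $CA$. This proves (3.4). ∎

### 3.2. The modified velocity

The gradient of $z_f$ jumps across $\Gamma$. Interpolating this kink from the grid can create errors of order one in the stretching rate. We therefore move the kink away from all the markers.

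**Lemma 3.2.** *For each smooth $f$ there is $\tilde z_f\in V_h$ such that, with $\rho_f=J_X\tilde z_f-K_tf$, the following hold for $\varphi\in V_h$ and smooth $g$:*
$$|\tilde z_f-\Pi z_f|_h\le C\|f\|_{C^\gamma}Q^{1/2},\qquad|a_h(\tilde z_f,\varphi)-a(z_f,R\varphi)|\le C\|f\|_{C^\gamma}Q^{1/2}|\varphi|_h,\tag{3.8}$$
$$|a_h(\tilde z_f,\tilde z_g)-a(z_f,z_g)|\le C\|f\|_{C^\gamma}\|g\|_{C^\gamma}Q,\tag{3.9}$$
$$|\rho_f|\le C\|f\|_{C^\gamma}\sum_kr_kN_k,\qquad\|\nabla J_X\tilde z_f\|_2\le C\|f\|_{C^\gamma},\tag{3.10}$$
$$\|\nabla\rho_f\|_2\le C\big(\|f\|_{C^\gamma}Q^{1/2}+\|f\|_{C^{3/5}}Q^{3/5}\big).\tag{3.11}$$

*Proof.* **The cut-off function.** Choose $c_2\ge1$ so that $J\Pi\xi(x)$ depends only on $\xi$ in $B(x,c_2h)$. For $r=2^jh$, take the union of the balls $B(Y_k,3c_2r)$ with $r\le r_k<2r$. Let $\chi_r$ be its indicator function, mollified at radius $r$, and put
$$\chi=1-\prod_r(1-\chi_r).$$
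Then $\chi=1$ on every $B(X_k,c_2h)$, and $\chi$ is supported in $\bigcup_k\overline B(Y_k,4c_2r_k)$. At a point $x$, only the scales $r\ge\operatorname{dist}(x,\Gamma)/(4c_2)$ contribute. Summing over them gives
$$|\nabla^i\chi(x)|\le C\operatorname{dist}(x,\Gamma)^{-i},\qquad i=1,2.\tag{3.12}$$

We claim that
$$|\operatorname{supp}\chi|\le CQ.\tag{3.13}$$
Take $c_3>4c_2$ so large that $Y$ maps $B_k=B(s_k,c_1r_k)$ into $B(Y_k,c_3r_k)$. Vitali's lemma selects a disjoint family of the latter balls with $|\operatorname{supp}\chi|\le C\sum r_k^3$. The corresponding discs $B_k$ are also disjoint.

By (3.1), each selected index satisfies at least one of
$$r_k\le2\operatorname{mean}_{B_k}(h+|e|),\qquad r_k\le C|\log h|\,\|\nabla e\|_{L^2(B_k)}.$$
Since $r_k|\log h|^2\le1$, both cases give $r_k^3\le C\int_{B_k}(h+|e|+|\nabla e|^2)$. Summing proves (3.13).

**The field.** Define
$$c_f=\operatorname{curl}\big(\chi(\Psi_f^e-\Psi_f)\big),\qquad\tilde z_f=\Pi(z_f+c_f).$$
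The function $\Psi_f^e-\Psi_f$ is $C^{1,1}$ and vanishes on $\Omega^+$. Its derivatives of order $i\le2$ are therefore bounded by $C\|f\|_{C^\gamma}\operatorname{dist}(x,\Gamma)^{2-i}$. By (3.12) and (3.13),
$$\|\nabla c_f\|_{L^r(\Omega)}\le C\|f\|_{C^\gamma}Q^{1/r},\qquad1\le r\le\infty.$$
The case $r=2$, together with Lemmas 2.1 and 2.2, gives (3.8). For (3.9), write
$$a_h(\tilde z_f,\tilde z_g)=a_h(\Pi z_f,\Pi z_g)+a_h(\Pi c_f,\tilde z_g)+a_h(\Pi z_f,\Pi c_g).$$
Apply (2.4) to the first term. In the other two, use (2.3) with $r=1$ and $r=\infty$.

**Values at the markers.** Let $Z=\operatorname{curl}\Psi_f^e$ and $Z_h=J\Pi Z$. Then $Z=z_f$ on $\Gamma$. Since $\chi=1$ near each marker, $J\tilde z_f(X_k)=Z_h(X_k)$.

By (1.2), the local operator $J\Pi$ reproduces affine functions. Subtracting Taylor polynomials gives
$$|Z_h-Z|\le Ch\|f\|_{C^\gamma},\qquad|\nabla Z_h|\le C\|f\|_{C^\gamma},\qquad|\nabla(Z_h-Z)|\le Ch^{3/5}\|f\|_{C^{3/5}}.$$
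The first two bounds imply (3.10).

For two vertices $j,k$ of a triangle, integration along segments gives
$$\begin{aligned}\big|Z_h(X_j)&-Z_h(X_k)-Z(Y_j)+Z(Y_k)\big|\\&\le C\|f\|_{C^\gamma}|e_j-e_k|+C\|f\|_{C^{3/5}}\big(h^{3/5}|X_j-X_k|+h(r_j+r_k)^{3/5}\big).\end{aligned}$$
Divide by $h$, square, and sum over the triangles with weight $h^2$. We have $h^2\sum r_k^{6/5}\le CQ^{6/5}$. Finally, the gradient of $K_tf$ differs from that of its nodal interpolant by at most $Ch^{3/5}\|f\|_{C^{3/5}}$. This proves (3.11). ∎

### 3.3. Estimate of the elastic force

Let $u$ be the discrete velocity generated by $X$ through (2.1). We set
$$\tilde v=\tilde z_F,\qquad w=u-\tilde v.$$

**Lemma 3.3.** *For every smooth $f$,*
$$\Big|a_h(w,\tilde z_f)+\int_Se\cdot L_tf\Big|\le C\big(\|f\|_{C^\gamma}Q+\|f\|_{C^{3/5}}Q^{11/10}\big).$$

*Proof.* Let $\sigma=\Sigma(\nabla X)-\Sigma(\nabla Y)$. We have $\nabla X-\nabla Y=\nabla e+O(h)$. The map $\Sigma$ is globally Lipschitz in $G$, and smooth near $\nabla Y$. Hence
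$$\|\sigma\|_2\le CQ^{1/2},\qquad\|\sigma-M\nabla e\|_1\le CQ.$$
By (2.1), (2.2) and (3.10),
$$a_h(u,\tilde z_f)=\int_SF\cdot(K_tf+\rho_f)-\int_S\sigma:\nabla(K_tf+\rho_f)+O(h\|f\|_{C^\gamma}).$$

We have $\int F\cdot K_tf=a(v,z_f)$. Also $\int F\cdot\rho_f=O(Q\|f\|_{C^\gamma})$ by (3.10). Since $\|\nabla K_tf\|_\infty\le C\|f\|_{C^\gamma}$,
$$\int_S\sigma:\nabla K_tf=\int_Se\cdot L_tf+O(Q\|f\|_{C^\gamma}).$$
The term $\int\sigma:\nabla\rho_f$ is bounded by Cauchy–Schwarz and (3.11). Subtracting (3.9) with $g=F$ completes the proof. ∎

## 4. Estimates of the Stretching Error and the Displacement

In this section we apply the preceding lemmas along the numerical solution. An index $n$ refers to the configuration $X^n$ at time $t_n$. We put $D_n=|w^n|_h^2$.

Fix $\Lambda\ge1$ and an integer $m\ge1$ with $t_m\le T$. Assume that
$$Q_n\le\Lambda h\qquad(0\le n<m).\tag{4.1}$$
We take $\Delta t\le c_0h^2$, with $c_0\le1$ and $h$ sufficiently small in terms of $\Lambda$. **Constants denoted by $C$ do not depend on $\Lambda$**, while those denoted by $C_\Lambda$ may.

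Let $\dot e^n=(e^{n+1}-e^n)/\Delta t$. Since $\partial_tY=K_tF$, the estimates (3.10) and (3.4) give
$$|\dot e_k^n-Jw^n(X_k^n)|\le Cr_k^n,\qquad|\dot e_k^n|\le C(1+h^{-1/2}D_n^{1/2}).\tag{4.2}$$

### 4.1. The stretching error

**Proposition 4.1.** *For $j\le m$,*
$$A_j+\sum_{n<j}\Delta t\,D_n\le C\Big(h+P_j+\sum_{n<j}\Delta t\,Q_n\Big).\tag{4.3}$$
*In particular,*
$$Q_j+\sum_{n<j}\Delta t\,D_n\le C_\Lambda h.\tag{4.4}$$

*Proof.* Take $f=g=F$ in (3.9) and Lemma 3.3. Since $L_tF$ is bounded, we obtain
$$|u^n|_h^2=|\tilde v^n|_h^2+2a_h(w^n,\tilde v^n)+D_n=a\big(v(t_n),v(t_n)\big)+D_n+O(Q_n).$$
By (3.4) and (3.10),
$$\Delta t\,\|\nabla J_{X^n}u^n\|_2^2\le C\Delta t+Cc_0\Lambda D_n.$$
Choose $c_0\Lambda$ small. Subtract the two energy laws of Lemma 2.4 and sum in time. The initial energies differ by $O(h)$, so
$$E_h(X^j)-E(Y(t_j))+\frac12\sum_{n<j}\Delta t\,D_n\le Ch+C\sum_{n<j}\Delta t\,Q_n.$$

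On the other hand, integrating (1.5) gives
$$E(X)-E(Y)\ge\beta_2\|\nabla(X-Y)\|_2^2-\int_SF\cdot(X-Y).$$
Together with (2.2), this shows that $E_h(X^j)-E(Y(t_j))\ge\frac14\beta_2A_j-C(h+P_j)$. This proves (4.3).

For $j\ge1$ and any $\varepsilon>0$, (4.2) and $\Delta t\le h^2$ give
$$P_j\le P_{j-1}+\varepsilon\Delta t\,D_{j-1}+C_\varepsilon h.$$
Inserting this into (4.3) and using (4.1) proves (4.4). ∎

### 4.2. The displacement

Put $\theta_i=i\Delta t+h^{1/2}$. Fix $j\le m$ and $p\in\{6/5,7/5\}$, and let $q\in\{6,7/2\}$ be the conjugate exponent. Choose $f_*$ with $\|f_*\|_q=1$ and $\int f_*\cdot e^j=\|e^j\|_p$. Define
$$f^n=e^{-\theta_{j-n}L_{t_j}}f_*\qquad(0\le n\le j)$$
and
$$\mathcal R_j=\sum_{n<j}\Delta t\int_Sf^{n+1}\cdot\big(J_{X^n}w^n-Rw^n(Y(t_n))\big).$$

**Proposition 4.2.** *We have*
$$\begin{aligned}\|e^j\|_p\le{}&C(hA_j)^{1/2}+|\mathcal R_j|+C\sum_{n<j}\Delta t\,\|e^n\|_p\\&+C\sum_{n<j}\Delta t\Big[\theta_{j-n}^{-2/q-\gamma}\big(Q_n+Q_n^{1/2}D_n^{1/2}\big)+\theta_{j-n}^{-2/q-3/5}Q_n^{11/10}\Big].\end{aligned}\tag{4.5}$$

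*Proof.* By (2.5) and Lemma 2.3, $|\int L_tf\cdot e|\le C\|f\|_2A^{1/2}$. Therefore
$$\Big|\int_S(f_*-f^j)\cdot e^j\Big|=\Big|\int_0^{h^{1/2}}\!\!\int_SL_{t_j}e^{-\theta L_{t_j}}f_*\cdot e^j\,ds\,d\theta\Big|\le C(hA_j)^{1/2}.$$
Since $e^0=0$,
$$\int_Sf^j\cdot e^j=\sum_{n<j}\Big[\int_S(f^{n+1}-f^n)\cdot e^n+\Delta t\int_Sf^{n+1}\cdot\dot e^n\Big].\tag{4.6}$$
Lemma 2.3 and Taylor's formula give
$$\|f^{n+1}-f^n-\Delta t\,L_{t_n}f^{n+1}\|_q\le C\Delta t\Big(\frac{\Delta t}{\theta_{j-n}^2}+\frac{t_j-t_n}{\theta_{j-n}}\Big)\le C\Delta t.\tag{4.7}$$

By (4.2), replacing $\dot e^n$ with $J_{X^n}w^n$ in the last integral of (4.6) costs at most $C\|f^{n+1}\|_\infty Q_n$. Replacing this in turn with $Rw^n(Y(t_n))$ produces $\mathcal R_j$.

For $f=f^{n+1}$, (3.8) and Lemma 3.3 at time $t_n$ give
$$\begin{aligned}\int_Sf\cdot Rw^n(Y)=a(z_f,Rw^n)={}&-\int_Se^n\cdot L_{t_n}f\\&+O\big(\|f\|_{C^\gamma}(Q_n+Q_n^{1/2}D_n^{1/2})+\|f\|_{C^{3/5}}Q_n^{11/10}\big).\end{aligned}$$
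By (4.7), the leading term cancels the first term of (4.6) up to $C\Delta t\|e^n\|_p$. The Hölder bounds of Lemma 2.3 now give (4.5). ∎

## 5. Convergence of the Numerical Solution

In this section we estimate $\mathcal R_j$ twice. A rough bound, with constants depending on $\Lambda$, shows that few markers move farther than $h^{1/2}$ from their exact positions. We then treat those markers by summation in time, and obtain a bound independent of $\Lambda$.

We keep the hypothesis (4.1). The norms $\ell^r$ in time carry the weight $\Delta t$.

### 5.1. Markers with a large displacement

**Lemma 5.1.** *The sequence $P_j'=\|e^j\|_{7/5}$, $0\le j\le m$, satisfies*
$$\|P'\|_{\ell^8}\le C_\Lambda h,\qquad\|P'\|_{\ell^\infty}\le C_\Lambda h^{23/24}.$$

*Proof.* Take $p=7/5$ in (4.5), so that $2/q+\gamma<7/12$ and $2/q+3/5=41/35$. Put
$$H_j=\sum_{n<j}\Delta t\,\theta_{j-n}^{-7/12}D_n^{1/2}.$$
The first bound in (3.5) gives $|\mathcal R_j|\le C_\Lambda h^{1/2}H_j$. Also
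$$h^{11/10}\sum_i\Delta t\,\theta_i^{-41/35}\le Ch^{11/10-3/35}\le Ch.$$
Using (4.4), we obtain
$$P_j'\le C_\Lambda(h+h^{1/2}H_j)+C\sum_{n<j}\Delta t\,P_n'.$$

The sequence $\theta_i^{-7/12}$ is bounded in $\ell^{8/5}$, and its $\ell^2$ norm is at most $Ch^{-1/24}$. By (4.4), $\|D^{1/2}\|_{\ell^2}\le C_\Lambda h^{1/2}$. Young's convolution inequality gives
$$\|H\|_{\ell^8}\le C_\Lambda h^{1/2},\qquad\|H\|_{\ell^\infty}\le C_\Lambda h^{1/2-1/24}.$$
Gronwall's inequality completes the proof. ∎

Let $\zeta$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define
$$\Theta(y)=\zeta(h^{-1/2}|y|)\,y,\qquad e^n_\sharp=\sum_k\Theta(e_k^n)N_k,\qquad\mu_n=h^2\#\{k:|e_k^n|>h^{1/2}\}.$$
Then $|\Theta'|\le C$ and $|\Theta''|\le Ch^{-1/2}$. Chebyshev's inequality and Lemma 5.1 give
$$\mu_n^{3/4}\le C(h^{-1/2}P_n')^{21/20}\le C_\Lambda h^{1/50-1/2}P_n',\tag{5.1}$$
$$\|e_\sharp^n\|_{6/5}\le Ch^{-1/12}(P_n')^{7/6}\le C_\Lambda h^{149/144}.\tag{5.2}$$

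**Lemma 5.2.** *For $p=6/5$ and $j\le m$,*
$$|\mathcal R_j|\le C\sum_{n<j}\Delta t\,\theta_{j-n}^{-7/20}\big(Q_n+Q_n^{1/2}D_n^{1/2}\big)+C_\Lambda h^{51/50}.$$

*Proof.* We omit the index $n$ for the moment. By Taylor's formula, (4.2) and $\Delta t\le h^2$,
$$\frac{\Theta(e_k^{n+1})-\Theta(e_k^n)}{\Delta t}=\Theta'(e_k)Jw(X_k)+O(r_k+h^{1/2}D).$$
Writing $\dot e_\sharp=(e_\sharp^{n+1}-e_\sharp^n)/\Delta t$, we obtain
$$\begin{aligned}J_Xw-Rw(Y)-\dot e_\sharp=\sum_kN_k\Big[&\big(I-\Theta'(e_k)\big)\big(Jw(X_k)-Rw(Y)\big)\\&-\Theta'(e_k)Rw(Y)+O(r_k+h^{1/2}D)\Big].\end{aligned}$$

The first term in the bracket vanishes when $|e_k|\ge2h^{1/2}$, so the second bound in (3.5) applies to it. The second term contributes only on a set of area $C\mu$. There we use Hölder's inequality and the trace embedding $H^1(\Omega)\to L^4(\Gamma)$. Thus
$$\|J_Xw-Rw(Y)-\dot e_\sharp\|_1\le C\big(Q+Q^{1/2}D^{1/2}+\mu^{3/4}D^{1/2}+h^{1/2}D\big).$$

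Here $q=6$, so $\|f^{n+1}\|_\infty\le C\theta_{j-n}^{-7/20}$. The first two terms on the right give the sum in the statement.

For the third term, note that $\theta_i^{-7/20}$ is bounded in $\ell^{8/3}$. By (5.1), Lemma 5.1 and (4.4),
$$\sum_{n<j}\Delta t\,\theta_{j-n}^{-7/20}\mu_n^{3/4}D_n^{1/2}\le C_\Lambda h^{1/50-1/2}\|P'\|_{\ell^8}\|D^{1/2}\|_{\ell^2}\le C_\Lambda h^{51/50}.$$
The fourth term contributes at most $Ch^{1/2-7/40}\sum\Delta t\,D_n\le C_\Lambda h^{51/50}$.

Finally, $e_\sharp^0=0$ and $\|f^{n+1}-f^n\|_6\le C\Delta t/\theta_{j-n}$. Summation by parts and (5.2) give
$$\Big|\sum_{n<j}\Delta t\int_Sf^{n+1}\cdot\dot e^n_\sharp\Big|\le C|\log h|\max_{n\le j}\|e_\sharp^n\|_{6/5}\le C_\Lambda h^{51/50}.$$
This proves the lemma. ∎

### 5.2. Proofs of the main results

*Proof of Theorem 1.1.* Assume (4.1), and take $h$ so small that $C_\Lambda h^{51/50}\le h$. Apply (4.5) with $p=6/5$, for which $2/q+3/5=14/15$, and use Lemma 5.2. Since $Q_n\le1$ and $2\cdot\frac7{20}<\frac{14}{15}$, Young's inequality gives, for any $\varepsilon>0$ and $j\le m$,
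$$P_j\le\varepsilon\Big(A_j+\sum_{n<j}\Delta t\,D_n\Big)+C_\varepsilon\Big(h+\sum_{n<j}\Delta t\,\theta_{j-n}^{-14/15}Q_n\Big).$$
Combine this with (4.3) and fix $\varepsilon$ small. We obtain
$$Q_j+\sum_{n<j}\Delta t\,D_n\le C_*\Big(h+\sum_{n<j}\Delta t\,\theta_{j-n}^{-14/15}Q_n\Big),\tag{5.3}$$
where $C_*\ge1$ does not depend on $\Lambda$.

Choose $\lambda$ so that $C_*\int_0^\infty e^{-\lambda t}t^{-14/15}dt\le\frac12$. Multiply (5.3) by $e^{-\lambda t_j}$ and take the maximum over $j\le m$. Since $\theta_i\ge i\Delta t$, this gives
$$Q_j\le2C_*e^{\lambda T}h\qquad(j\le m).$$

Now set $\Lambda=2C_*e^{\lambda T}$, and then fix $c_0$ and $h_0$ for this $\Lambda$. We have $Q_0=h$, and we have shown that (4.1) implies $Q_m\le\Lambda h$. By induction, $Q_n\le\Lambda h$ whenever $t_n\le T$. This gives the first two estimates of the theorem. The third follows from (3.2). ∎

*Proof of Theorem 1.2.* By (5.3), $\sum\Delta t\,D_n\le Ch$. By (3.8), $|\tilde v^n-\Pi v(t_n)|_h^2\le Ch$.

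The field $v$ is Lipschitz and piecewise $C^{1,3/5}$. So the difference quotients of $\Pi v-v$ are bounded at the $O(h^{-2})$ nodes within distance $Ch$ of $\Gamma$, and are $O(h^{3/5})$ elsewhere. Hence $|\Pi v-v|_h^2\le Ch$, and the velocity estimate follows.

For the volume, put $\xi=X^n-Y(t_n)$ and integrate the first variation of $\operatorname{Vol}$ along $Y+r\xi$, $0\le r\le1$. By Theorem 1.1,
$$|\operatorname{Vol}(X^n)-\operatorname{Vol}(Y(t_n))|\le C\int_S|\xi|(1+|\nabla\xi|^2)\le Ch.$$
The exact volume is constant because $\operatorname{div}v=0$. ∎

## 6. Remarks on Some General Cases

### 6.1. Membranes with a rest length

Suppose that $W(s,G)=\widehat W(s,G^\top G)$, with $\widehat W$ convex in its second argument. This is the class considered by Pipkin [Pi]. Put $B=G^\top G$, $B_0=G_0^\top G_0$ and $\mathsf S=\partial_B\widehat W(B_0)$. The left side of (1.5) equals
$$\big[\widehat W(B)-\widehat W(B_0)-\mathsf S:(B-B_0)\big]+\mathsf S:(G-G_0)^\top(G-G_0).$$
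The bracket depends only on the strain and is nonnegative. The last term also detects rotation of the tangent plane. This is the surface analogue of the separation into stretching and tangent angle in [Li].

Thus (1.5) holds whenever the exact stress $\mathsf S$ is uniformly positive definite on the tangent plane. An example is given by families of Hookean fibres with rest length $r_0>0$, whose energy is smoothed convexly in the squared length below length $r_0/2$. It is enough that the fibres span each tangent plane and that, in the exact solution, they are stretched beyond $r_0$.

### 6.2. Cases not covered

We have not treated fluid inertia, bending energy, or membranes under compression. Our restriction $\Delta t\le c_0h^2$ is stronger than the bound $\Delta t\le ch$ suggested by the order of $L_t$. It comes from the bad triangles in (3.4). We do not claim that the rate in the maximum norm is optimal.

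## Appendix A. Estimates Involving $K_t$ and $L_t$

*Proof of Lemma 2.2.* We use the following theorem of Miranda [Mi]; see also [DLM, Chapter 4]. Let $k$ be smooth on $\mathbb R^3\setminus\{0\}$, odd, and homogeneous of degree $-2$. Let $\Gamma$ be a smooth closed surface and $0<\alpha<1$. Then $g\mapsto\int_\Gamma k(\cdot-y)g(y)\,d\sigma(y)$ is bounded from $C^\alpha(\Gamma)$ to $C^\alpha$ up to $\Gamma$ on each side.

Let $\nu_f$ be the measure $\int_Sf\,\delta(\cdot-Y)\,ds$ minus its mean, and put $\Psi_f=\operatorname{curl}\Delta^{-2}\nu_f$. Then $\operatorname{curl}\Psi_f=z_f$. Near the origin, the periodic kernel of $\Delta^{-2}$ is $-|x|/8\pi$ plus a smooth function.

The kernel of $\nabla\Psi_f$ is weakly singular, so $\nabla\Psi_f$ is continuous. Miranda's theorem applies to $\nabla^2\Psi_f$. A higher-order reflection across $\Gamma$, followed by a cut-off, defines $\Psi_f^e$. The constants are uniform because the surfaces form a compact smooth family.

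For the oscillation, let $\xi\in V$. Its means on $B(x,r)$ and $B(x,2r)$ differ by at most $Cr^{-1/2}\|\nabla\xi\|_{L^2(B(x,2r))}$. On any translate of $\Gamma$, this quantity has $L^2$ norm at most $Cr^{1/2}\|\nabla\xi\|_{L^2}$. Summing over dyadic $r\le|y|$, and comparing the two means at scale $|y|$, we get
$$\|\xi(Y-y)-\xi(Y)\|_2\le C|y|^{1/2}\|\nabla\xi\|_{L^2}.$$
Now take $\xi=z_f(\cdot+y)-z_f$. Then $a(\xi,\xi)=\int_Sf\cdot(\xi(Y-y)-\xi(Y))$, and the estimate follows. ∎

*Proof of Lemma 2.3.* The single-layer operator $K_t$ is a classical pseudodifferential operator of order $-1$ [HW], depending smoothly on $t$. Integrating the Stokes symbol in the normal frequency shows that its principal symbol is a smooth positive multiple of
$$\frac1{4|\eta|}\Big(2I-\frac{\eta\otimes\eta}{|\eta|^2}-\mathbf n\otimes\mathbf n\Big).$$
Here $\eta$ is the tangential frequency and $\mathbf n$ is the unit normal to $\Gamma$. This matrix is positive definite.

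By (1.5), the second-order operator in (2.5) also has a symmetric positive definite symbol. A product of two such matrices has positive eigenvalues. So $L_t$ is a smooth family of classical first-order operators whose principal symbols have eigenvalues at least $c|\eta|$. This gives the last two assertions of the lemma.

We use the standard parabolic parametrix for such systems on a closed manifold [Tr, Chapter III, §1]; see also [Se]. It shows that, for every integer $j\ge0$, the family $\theta^je^{-\theta L_t}$, $0<\theta\le T+1$, is bounded in the class $OPS^{-j}_{1,0}$. Operators in this class map $L^q$ to $W^{j,q}$ for $1<q<\infty$. This gives the Sobolev bounds and analyticity. The Hölder bound follows from the Gagliardo–Nirenberg inequality on $S$. ∎

## Appendix B. Auxiliary Calculations

*Proof of Lemma 2.1.* We use the usual commutation of box averages with differences. Let $\pi_j^a$ be the uniform probability measure on the segment $[-a/2,a/2]\mathbf e_j$, and let $\eta_h=\pi_1^h*\pi_2^h*\pi_3^h$. Then $\partial_j(\pi_j^{\kappa h}*g)=\partial_j^hg$. For $\{i,j,l\}=\{1,2,3\}$, define
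$$(\Pi z)_i=\big(\pi_j^{\kappa h}*\pi_l^{\kappa h}*\eta_h*z_i\big)\big|_{\Omega_h^i},\qquad(R\varphi)_i=h^3\sum_{y\in\Omega_h^i}\varphi_i(y)\,(\pi_i^{\kappa h}*\eta_h*\eta_h)(\cdot-y).$$

The grid translates of $h^3\eta_h$ sum to one, so both maps preserve means. Moreover,
$$\nabla^h\cdot\Pi z=\pi_1^{\kappa h}*\pi_2^{\kappa h}*\pi_3^{\kappa h}*\eta_h*\operatorname{div}z,\qquad\operatorname{div}R\varphi=h^3\sum_{y\in\Omega_h^0}(\nabla^h\cdot\varphi)(y)\,(\eta_h*\eta_h)(\cdot-y).$$
Hence $\Pi V\subset V_h$ and $RV_h\subset V$.

Now fix any $i,j$, and write $g=\partial_jz_i$ and $y^+=y+\frac h2\mathbf e_j$. We have
$$\partial_j^+(\Pi z)_i(y)=(k*g)(y^+),\qquad\partial_j(R\varphi)_i=h^3\sum_y\partial_j^+\varphi_i(y)\,k'(\cdot-y^+),$$
where $k$ and $k'$ are convolutions of $\eta_h$ with box measures. They are even probability densities, bounded by $h^{-3}$ and supported in $B(0,Ch)$. The grid translates of $h^3k$ and of $h^3k'$ sum to one. Jensen's inequality therefore gives (2.3).

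For $k_1,k_2\in\{k,k'\}$, these properties also give
$$h^3\sum_y\iint k_1(x-y^+)\,k_2(x'-y^+)\,|g(x)-g(x')|^2\,dx\,dx'\le C\operatorname{osc}(z)^2.\tag{B.1}$$
The $(i,j)$ part of $a_h(\Pi z,\varphi)-a(z,R\varphi)$ equals
$$h^3\sum_y\partial_j^+\varphi_i(y)\,\big((k-k')*g\big)(y^+).$$
So (B.1) proves the first bound in (2.4).

For the second, let $g'=\partial_jz_i'$, $g_y=(k*g)(y^+)$ and $g'_y=(k*g')(y^+)$. Then
$$\int_\Omega gg'-h^3\sum_yg_yg_y'=h^3\sum_y\int k(x-y^+)(g-g_y)(g'-g_y')\,dx.$$
Cauchy–Schwarz and (B.1) complete the proof. ∎
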